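\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\cmax}{c_{\max}}

\begin{document}
\title{Cutoff for the single-site dynamics of the solid-on-solid model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine to leading order the mixing time of the single-site Glauber dynamics for the $n\times n$ solid-on-solid model. At every inverse temperature $\beta>0$ the chain has cutoff at $\frac{2}{\pi^2D_\beta}\,n^3\log n$ steps, where $D_\beta$ is a Green--Kubo diffusion coefficient. The previous bounds were $\Omega(n^3)$ and $O(n^3\log^\alpha n)$ for $\alpha>21$. We also prove a diffusive lower bound on the spectral gap, with no logarithmic loss and with no restriction on the heights. The proof follows the contour all the way down to the scale of its equilibrium fluctuations, and then applies a discrete HWI inequality.
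\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A configuration of the $n\times n$ \emph{solid-on-solid (SOS)} model is a contour $\eta$ with integer heights $\eta(1),\dots,\eta(n)\in[0,n]$, pinned at $\eta(0)=\eta(n+1)=0$. For $\beta>0$, its \emph{Gibbs distribution} is
\begin{equation}\label{eq:gibbs}
 \mu(\eta)\propto\exp\Bigl\{-\beta\sum\nolimits_{i=1}^{n+1}|\eta(i)-\eta(i-1)|\Bigr\}.
\end{equation}
We study the \emph{single-site Glauber dynamics} analyzed by Martinelli and Sinclair~\cite{MS}. One step selects a uniformly random position and proposes to raise or to lower its height by one, each with probability $1/4$. A proposal $\eta'$ that stays in the box is accepted with probability $\min\{1,\mu(\eta')/\mu(\eta)\}$. Let $\tau(\eps)$ be the number of steps needed to come within variation distance $\eps$ of $\mu$ from every initial contour.

The model is a simplified version of a low-temperature Ising interface. For the Ising dynamics with plus boundary conditions, a polynomial bound on the mixing time was obtained only recently~\cite{GG}. For the SOS model, Martinelli and Sinclair proved that the mixing time lies between $\Omega(n^3)$ and $n^{3.5}\,\mathrm{polylog}(n)$. Caputo, Martinelli and Toninelli~\cite{CMT}, working with heat-bath rates in continuous time, improved the upper bound to the equivalent of $n^3\log^\alpha n$ steps for any $\alpha>21$. They also bounded the spectral gap for unbounded heights up to the same factor. To our knowledge these are the best previous results. The order $n^3\log n$ is conjectured in~\cite{CMT}, where the diffusive gap bound is described as a long-standing open problem.

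Sharp results are available for interfaces whose mean height solves the discrete heat equation, so that Wilson's eigenfunction method~\cite{Wilson} applies. Cutoff was proved for lattice paths by Lacoin~\cite{Lacoin}, and by Caputo, Labb\'e and Lacoin~\cite{CLL} for real-valued interfaces in which a whole column is resampled at once. The latter authors single out the local SOS dynamics as a harder problem. Two difficulties arise. First, the drift of a height is a nonlinear function of the neighboring height differences, and for the chain above it is not even a discrete gradient. Second, the height differences are unbounded, and a steep contour moves slowly. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\beta>0$ and every $\eps\in(0,1)$,
\[
 \tau(\eps)=(1+o(1))\,\frac{2}{\pi^2D_\beta}\,n^3\log n\qquad(n\to\infty).
\]
The constant $D_\beta$ is given by the variational formula~\eqref{eq:D} and satisfies
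\begin{equation}\label{eq:Dbounds}
 \frac9{10}\cdot\frac{(1-e^{-\beta})^2}{1+e^{-\beta}}\le D_\beta\le\frac{(1-e^{-\beta})^2}{1+e^{-\beta}} .
\end{equation}
\end{theorem}

In particular the chain exhibits cutoff. We prove the result for a general class of monotone local rates, with or without the wall at height zero, and for any ceiling $H$ with $\sqrt n\ll H\le n$ (Theorem~\ref{thm:cutoff}). For the continuous-time heat-bath dynamics of~\cite{CMT} the constant is explicit, and the mixing time is asymptotic to
\[
 \frac{n^2\log n}{\pi^2(1-1/\cosh\beta)}.
\]
We also show that the continuous-time spectral gap is $\Omega(n^{-2})$ for any range of heights, bounded or not (Theorem~\ref{thm:gap}). We do not determine the width of the cutoff window. Nor do we treat the tilted boundary conditions allowed in~\cite{CMT}.

\medskip
The analysis has two stages, which we describe in continuous time.

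\smallskip\noindent
(a) The height of the contour decays exponentially, at rate $(1+o(1))\pi^2D_\beta/n^2$, until it is of order $\sqrt n$. We prove this by repeated comparison with a dynamics on a ring, restarted every $\Theta(n^2)$ units of time. Comparison with an enlarged system goes back to~\cite{MS}, and comparison with deterministic barriers is the method of~\cite{CMT}.

\smallskip\noindent
(b) From any contour of height $O(\sqrt n)$, the dynamics mixes in a further time $O(n^2)$.

\medskip
Three ingredients make these stages sharp.

\smallskip\noindent
(i) We write the drift as a multiple of the discrete Laplacian plus terms that average out in time (Lemma~\ref{lem:decomp}). This is the non-gradient method of Varadhan~\cite{Varadhan} and Quastel~\cite{Quastel}; see~\cite{KL}, and see~\cite{Spohn} for interfaces. Its usual proof requires a diffusive spectral gap, which is one of the things we want to prove. We use monotonicity instead. It makes a Hodge Laplacian positivity preserving, in the spirit of Helffer and Sj\"ostrand~\cite{HS}, and a Perron--Frobenius argument then identifies the kernel.

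\smallskip\noindent
(ii) We show that the ring dynamics follows the heat equation for profiles of any height between a large multiple of $\sqrt n$ and a small multiple of $n$ (Theorem~\ref{thm:ring}). The failure probabilities are summable over a geometric sequence of heights.

\smallskip\noindent
(iii) We prove for $\mu$ a discrete form of the HWI inequality of Otto and Villani~\cite{OV}, with a constant independent of $n$ (Lemma~\ref{lem:hwi}). The proof uses coupling by change of measure, as in~\cite{ATW}. Coupling proofs of other discrete HWI inequalities were given by Courtade and Fathi~\cite{CF}.

\section{Preliminaries}\label{sec:prelims}

Throughout, $N=n+1$, $p=e^{-\beta}$ and $q=e^{-2\beta}$, and $n$ is sufficiently large. Intervals of positions or heights consist of integers. Unless stated otherwise, constants $C,C_1,\dots$ depend only on $\beta$ and the rates, and $C$ may change from line to line.

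\medskip\noindent
{\bf Gibbs distribution.}
We allow any height set $\HH=[-H',H]$ with $H,H'\ge0$ and $H+H'\ge1$, and define $\mu$ on $\HH^n$ by~\eqref{eq:gibbs}. The set $\HH$ is finite except in Theorem~\ref{thm:gap}. We write $|\eta|_\infty=\max_i|\eta(i)|$, and call $\xi(i)=\eta(i)-\eta(i-1)$ the \emph{gradients} of $\eta$.

\medskip\noindent
{\bf Single-site dynamics.}
Until the last proof of Section~\ref{sec:single} we work in continuous time. The height $\eta(i)$ changes by $\pm1$ at rate $c_i^\pm=c^\pm(\xi(i),\xi(i+1))$, and moves that leave $\HH$ are suppressed. We assume that the rates are \emph{admissible}, meaning that:
\begin{enumerate}
\item $c^\pm$ are bounded below by a positive constant and above by $\cmax<\infty$;
\item $p^{|a|+|b|}c^+(a,b)=p^{|a+1|+|b-1|}c^-(a+1,b-1)$ for all $a,b\in\Z$;
\item $c^+$ and $-c^-$ are non-increasing in $a$ and non-decreasing in $b$.
\end{enumerate}
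By (2) the generator $L$ is reversible for $\mu$. Let $k$ be the number of neighbors strictly above $\eta(i)$ for an upward move, or strictly below $\eta(i)$ for a downward move. Two admissible choices are:
\begin{itemize}
\item the \emph{Metropolis rates}, equal to $q,1,1$ for $k=0,1,2$. The chain of Theorem~\ref{thm:main} has transition matrix $I+L/(4n)$ with these rates.
\item the \emph{averaging rates} $c^\circ=2q+(1-q)k$. The heat-bath rates of~\cite{CMT} are $c^\circ/(2+2q)$.
\end{itemize}

\medskip\noindent
{\bf Mixing time and spectral gap.}
Let $\mu_t^\eta$ be the law at time $t$ started from $\eta$, and let $\|\cdot\|$ denote variation distance. We set $\tmix(\eps)=\inf\{t:\max_\eta\|\mu_t^\eta-\mu\|\le\eps\}$. With $\mathcal E(f,g)=-\mu[fLg]$, we set $\gap=\inf_f\mathcal E(f,f)/\Var_\mu(f)$.

\medskip\noindent
{\bf Ring dynamics.}
The \emph{ring dynamics} of length $m\ge3$ acts on functions $\zeta:\Z\to\Z$ whose gradients $\xi$ are $m$-periodic. A move at $j\in\Z_m$ changes the height at all positions congruent to $j$. It occurs at the same rate as above, and there is no constraint on the heights. An upward move at $j$ sends $\xi$ to $T_j\xi$, which is obtained by adding $1$ to $\xi(j)$ and subtracting $1$ from $\xi(j+1)$. For $|a|<\beta$, let $\nu_a$ be the product measure whose marginal is proportional to $e^{-\beta|k|+ak}$, and let $\varrho(a)$ be the mean of this marginal. Each $\nu_a$ is reversible for the gradient process $(\xi_t)$. We put $\nu=\nu_0$ and $\chi=\nu[\xi(0)^2]=2p/(1-p)^2$.

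We use the same notation on $\Z^{\Z}$. A function is \emph{local} if it depends on finitely many coordinates; it can then be viewed as a function on any large ring. We write $\nabla_jf=f\circ T_j-f$, $\tau_xf(\xi)=f(\xi(\cdot+x))$ and $c_j=c_j^+$. Note that $\nabla_j\tau_x=\tau_x\nabla_{j-x}$. The \emph{diffusion coefficient} is
\begin{equation}\label{eq:D}
 D=\frac1\chi\,\inf_F\ \nu\Bigl[c_0\Bigl(1+\sum\nolimits_{x\in\Z}\nabla_0\tau_xF\Bigr)^2\Bigr],
\end{equation}
where $F$ ranges over bounded local functions. The constant $D_\beta$ is the value of $D$ for the Metropolis rates. In Appendix~\ref{app:D} we prove~\eqref{eq:Dbounds}, and show that $D=(1-p)^2$ for the averaging rates.

\medskip\noindent
{\bf Monotonicity and coupling.}
Give each position an up clock and a down clock of rate $\cmax$, with independent marks uniform in $(0,\cmax)$. A move is attempted when its clock rings with a mark below the current rate. Condition (3) has two consequences for processes driven by the same clocks.

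\smallskip\noindent
(M1) If $\eta\le\eta'$ at $i-1,i,i+1$, then a ring at $i$ preserves this order, unless $\eta(i)=\eta'(i)$ and a move is suppressed in only one of the two contours.

\smallskip\noindent
(M2) On the ring, the coordinatewise order $\xi\le\xi'$ of gradients is preserved.

\smallskip\noindent
For (M1), note that when $\eta(i)=\eta'(i)$, the contour $\eta'$ has the larger up rate and the smaller down rate. For (M2), consider an up clock at $j$. If $\xi(j)=\xi'(j)$, then $\xi'$ moves whenever $\xi$ does. If $\xi(j+1)=\xi'(j+1)$, then $\xi$ moves whenever $\xi'$ does. Down clocks are symmetric.

The averaging rates admit a second useful construction. Each position has two \emph{free clocks} of rate $2q$, which raise and lower its height when this is allowed. For each $i\in[1,n]$ and $j=i\pm1$ there is also a \emph{bond clock} $(i,j)$ of rate $1-q$, which adds $\sgn(\eta(j)-\eta(i))$ to $\eta(i)$.

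\begin{lemma}\label{lem:convex}
Apply the same bond clocks to two contours $X,Y$, and let $d=X-Y$. If $g$ is convex with a minimum at $0$, then the bond clocks make a non-positive contribution to the drift of $\sum_ig(d(i))$.
\end{lemma}
\begin{proof}
The clock $(i,j)$ adds $\Delta=\sgn(X(j)-X(i))-\sgn(Y(j)-Y(i))$ to $d(i)$, and the clock $(j,i)$ adds $-\Delta$ to $d(j)$. On $\Z$ the function $\sgn$ is non-decreasing and $1$-Lipschitz, so $\Delta$ lies between $0$ and $d(j)-d(i)$. By convexity,
\[
 g(d(i)+\Delta)+g(d(j)-\Delta)\le g(d(i))+g(d(j)).
\]
If $j\in\{0,N\}$ there is no clock $(j,i)$, but then $d(j)=0$ and so $g(d(i)+\Delta)\le g(d(i))$.
\end{proof}

\medskip\noindent
{\bf Fields and martingales.}
A \emph{field} on the ring is a family $v=(v_j)_{j\in\Z_m}$ of functions of $\xi$ of polynomial growth. Define
\[
 B^v=\sum_j\bigl(c_j^+v_j-c_j^-\,v_j\circ T_j^{-1}\bigr),\qquad
 \Gamma^v=\sum_j\bigl(v_j^2+v_j^2\circ T_j^{-1}\bigr).
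\]
Reversibility gives, for $g$ of polynomial growth,
\begin{equation}\label{eq:parts}
 \nu[gB^v]=-\sum\nolimits_j\nu[c_jv_j\nabla_jg].
\end{equation}
Let $Z^v_t$ be the sum, over all jumps up to time $t$, of $v_j(\xi)$ for a jump $\xi\to T_j\xi$ and of $-v_j(\xi)$ for a jump $T_j\xi\to\xi$. Then $M_t^v=Z_t^v-\int_0^tB^v(\xi_s)\,ds$ is a martingale.

\begin{lemma}\label{lem:mart}
Let $T,G>0$ and $0<y\le2\cmax T\sqrt G$. Let $\mathcal G$ be the event that $\Gamma^v(\xi_t)\le G$ for all $t\le T$.

\noindent(a) For any initial law, $\Pr[\mathcal G,\ \sup_{t\le T}|M^v_t|\ge y]\le2e^{-y^2/(4\cmax GT)}$.

\noindent(b) If $\xi_0\sim\nu_a$, then $\Pr[\mathcal G,\ \sup_{t\le T}|\int_0^tB^v(\xi_s)ds|\ge2y]\le4e^{-y^2/(4\cmax GT)}$.

\noindent(c) If $\xi_0\sim\nu_a$ and $g$ has polynomial growth, then
\[
 \E\sup_{t\le T}g(\xi_t)^2\le C\Bigl(\nu_a[g^2]+T\sum\nolimits_j\nu_a[(\nabla_jg)^2]\Bigr).
\]
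\end{lemma}
\begin{proof}
Let $\vartheta=y/(2\cmax GT)\le G^{-1/2}$. Since $e^x\le1+x+x^2$ for $|x|\le1$, the processes $\exp(\pm\vartheta M_t^v-\vartheta^2\cmax Gt)$ are supermartingales until $\Gamma^v$ exceeds $G$. This gives (a).

For the other parts we use the forward--backward decomposition of Lyons and Zheng~\cite{LZ}. Let $\hat M^v$ be the martingale of the reversed process $(\xi_{T-t})_{t\le T}$, which has the same law as the original one. Away from jump times, $\hat M^v_T-\hat M^v_{T-t}=-Z^v_t-\int_0^tB^v$. Hence
\[
 -2\int_0^tB^v=M^v_t+(\hat M^v_T-\hat M^v_{T-t}),\qquad 2Z_t^v=M^v_t-(\hat M^v_T-\hat M^v_{T-t}).
\]
As $\mathcal G$ is invariant under reversal, the first identity and (a) give (b). The second identity with $v_j=\nabla_jg$, together with Doob's inequality, gives (c).
\end{proof}

\section{The Ring Dynamics}\label{sec:ring}

In this section we show that the ring dynamics follows the heat equation. Call $u_0:\R/\Z\to\R$ a \emph{profile} if $|u_0|\le1$ and $u_0$ is $2\pi$-Lipschitz. Let $u(t,x)$ solve $\partial_tu=D\partial_x^2u$ with $u(0,\cdot)=u_0$.

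\begin{theorem}\label{thm:ring}
For every $\eps\in(0,1)$ there are $\delta\in(0,1)$ and $C_\eps$ with the following property. For every profile $u_0$, and all $m,h$ with $\sqrt m\le h\le\delta m$, there is an initial law for the ring dynamics under which, with probability at least $1-C_\eps(m/h^2)^4$,
\[
 |\zeta_t(x)-h\,u(t/m^2,x/m)|\le\eps h\qquad\text{for all }t\le m^2\text{ and }x\in[0,m].
\]
\end{theorem}

We begin by representing the discrete Laplacian as the drift of a field. Put
\[
 \theta(a,b)=\sum_{k\ge1}(a-b+2k)\,p^{|a+k|+|b-k|-|a|-|b|}.
\]
If $a\ge b$, the exponent is at least $\max\{0,2k-2|a|-2|b|\}$. If $a<b$, we may use minus the sum over $k\le0$ instead, because the sum over all $k\in\Z$ vanishes by symmetry; the same bound then holds with $|k|$ in place of $k$. In both cases $|\theta(a,b)|\le C(1+a^2+b^2)$. Write $\theta$ also for the function $\theta(\xi(0),\xi(1))$. Summation by parts gives, for local $g$ of polynomial growth,
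\begin{equation}\label{eq:theta}
 \nu[\theta\,\nabla_0g]=\nu[(\xi(0)-\xi(1))\,g].
\end{equation}
By~\eqref{eq:parts}, the field whose only nonzero component is $v_j=\tau_j(\theta/c_0)$ therefore has $B^v=\xi(j+1)-\xi(j)$.

A \emph{local field} is a family $v=(v_j)_{j\in\Z}$ of bounded local functions, only finitely many of which are nonzero. We define $B^v$ as before, and set $\bar v=\sum_j\tau_{-j}v_j$. For example, if $F$ is bounded and local, then $\nabla F=(\nabla_jF)_j$ is a local field and $\overline{\nabla F}=\sum_x\nabla_0\tau_xF$. The next lemma is where the constant $D$ enters. Its proof is in Appendix~\ref{app:decomp}.

\begin{lemma}\label{lem:decomp}
We have $D>0$. For every $\omega>0$ there are a bounded local function $F$ and a local field $v$ with $B^v=0$ such that
\[
 J:=1+\overline{\nabla F}+\bar v-D\theta/c_0\qquad\text{satisfies}\qquad\nu[J^2]\le\omega^2.
\]
\end{lemma}

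We also need two estimates for the stationary process, proved in Appendix~\ref{app:eq}.

\begin{lemma}\label{lem:eq}
Let $\xi_0\sim\nu_a$. The following hold uniformly in $|a|\le\beta/2$.

\noindent(a) $\E R^8\le Cm^4$, where $R=\sup_{t\le m^2}\max_{0\le y-x\le m}|\sum_{x<i\le y}(\xi_t(i)-\varrho(a))|$.

\noindent(b) For each local $W$ of polynomial growth and each $\omega>0$,
\[
 \Pr\Bigl[\sup_{t\le m^2}\Bigl|\frac1m\sum\nolimits_j\tau_jW(\xi_t)-\nu_a[W]\Bigr|>\omega\Bigr]=O(m^{-4}).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
We will choose, in this order, a large integer $k_0$ and small numbers $\alpha,\omega,\delta$. Since $h\ge\sqrt m\ge1/\delta$, taking $\delta$ small also makes $m$ and $h$ large. Call an event \emph{likely} if its complement has probability $O((m/h^2)^4)$, with a constant that may depend on these parameters. Note that $m^{-4}\le(m/h^2)^4$. All statements about time $t$ are for all $t\le m^2$ simultaneously.

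\smallskip\noindent
\emph{Step 1: the initial law.}
Let $\zeta_0(0)=\lfloor hu_0(0)\rfloor$. Let the $\xi_0(i)$, $i\in\Z_m$, be independent with the marginals of $\nu_{a_i}$, where
\[
 \varrho(a_i)=h\bigl(u_0(i/m)-u_0((i-1)/m)\bigr).
\]
Since $\varrho(0)=0$ and $\varrho'(0)=\chi>0$, we have $|a_i|\le a:=C_1h/m\le\beta/4$. The density of this law with respect to $\nu$ has second moment
\[
 \prod\nolimits_i\nu[e^{2a_i\xi(0)}]\big/\nu[e^{a_i\xi(0)}]^2\le e^{2C_2h^2/m}.
\]
So for any event $\mathcal A$ determined by the gradient process,
\begin{equation}\label{eq:transfer}
 \Pr[\mathcal A]\le e^{C_2h^2/m}\,\Pr\nolimits_\nu[\mathcal A]^{1/2},
\end{equation}
where $\Pr_\nu$ refers to the stationary process. By Doob's inequality for eighth moments, it is likely that
\begin{equation}\label{eq:initial}
 |\zeta_0(x)-hu_0(x/m)|\le\alpha h\qquad\text{for all }x\in[0,m].
\end{equation}
In that case the conserved quantity $S=\zeta_t(m)-\zeta_t(0)$ satisfies $|S|\le2\alpha h$. The function $\tilde\zeta_t(x)=\zeta_t(x)-Sx/m$ is $m$-periodic.

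\smallskip\noindent
\emph{Step 2: control of the gradients.}
The marginals of $\nu_a$ increase stochastically with $a$. By (M2) we can therefore couple $\xi_t$ with stationary processes $\xi_t^-,\xi_t^0,\xi_t^+$, with laws $\nu_{-a},\nu,\nu_a$, so that both $\xi_t$ and $\xi_t^0$ lie between $\xi^-_t$ and $\xi^+_t$. By Lemma~\ref{lem:eq}(a) applied to $\xi^\pm$, it is likely that
\begin{equation}\label{eq:lip}
 |\zeta_t(y)-\zeta_t(x)|\le C_3h\,|y-x|/m+\alpha h\qquad\text{whenever }|y-x|\le m,
\end{equation}
and that $\sum_{i\in\Z_m}(\xi^+_t(i)-\xi_t^-(i))\le C_3h$. In particular, $\xi_t$ and $\xi_t^0$ then differ in at most $C_3h$ coordinates.

Take $F,v,J$ from Lemma~\ref{lem:decomp}, and let $W=J^2+J^2\circ T_0^{-1}$. This function is local, grows at most like a fourth power, and has $\nu[W]\le C\omega^2$. By Lemma~\ref{lem:eq}(b), it is likely that $\sum_j\tau_jW(\xi^0_t)\le C\omega^2m$ and $\sum_i\xi_t^\pm(i)^8\le Cm$. By Cauchy--Schwarz we then have
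\[
 \sum\nolimits_j|\tau_jW(\xi_t)-\tau_jW(\xi^0_t)|\le C_W\sqrt{hm}\le C_W\sqrt\delta\,m,
\]
where $C_W$ depends on $W$. So if $\delta$ is small enough, it is likely that
\begin{equation}\label{eq:W}
 \sum\nolimits_j\tau_jW(\xi_t)\le C\omega^2m.
\end{equation}

\smallskip\noindent
\emph{Step 3: the low Fourier modes.}
Let $\phi(x)$ be $\cos(2\pi kx/m)$ or $\sin(2\pi kx/m)$, with $0\le k\le k_0$, and let $\lambda=2-2\cos(2\pi k/m)$. With sums over $\Z_m$, put
\[
 \Phi_t=\sum\nolimits_x\phi(x)\tilde\zeta_t(x),\qquad\Psi=\sum\nolimits_x\phi(x)\tau_xF .
\]
Define two fields by
\[
 U_j=\phi(j)+\nabla_j\Psi,\qquad
 Y_j=U_j+\sum\nolimits_x\phi(x)\,\tau_xv_{j-x}-D\phi(j)\,\tau_j(\theta/c_0).
\]
Then $Z^U_t$ is the increment of $\Phi_t+\Psi(\xi_t)$. Every translate of $v$ has zero drift, so
\[
 B^Y(\xi_t)=B^U(\xi_t)-D\sum\nolimits_j\phi(j)(\xi_t(j+1)-\xi_t(j))=B^U(\xi_t)+D\lambda\Phi_t.
\]
It follows that
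\begin{equation}\label{eq:ode}
\begin{gathered}
 \Phi_t=\Phi_0-D\lambda\int_0^t\Phi_s\,ds+\mathcal R_t,\\
 \mathcal R_t=\Psi(\xi_0)-\Psi(\xi_t)+M_t^U+\int_0^tB^Y(\xi_s)\,ds .
\end{gathered}
\end{equation}

We bound the terms of $\mathcal R_t$ in turn. First, $2|\Psi|\le2m\|F\|_\infty\le\alpha hm$ for large $h$. Next, the components of $U$ are bounded, so $\Gamma^U=O(m)$. By Lemma~\ref{lem:mart}(a), it is likely that $|M_t^U|\le\alpha hm$.

For the last term, note that $\tau_j(\overline{\nabla F}+\bar v)=\sum_x\tau_x(\nabla_{j-x}F+v_{j-x})$. Only boundedly many $x$ near $j$ contribute to this sum, and for these $\phi(x)=\phi(j)+O(1/m)$. Hence $Y_j=\phi(j)\tau_jJ+O(1/m)$, uniformly in $\xi$. By~\eqref{eq:W}, the event $\mathcal G$ that $\Gamma^Y(\xi_t)\le C_4\omega^2m$ for all $t\le m^2$ is likely. Lemma~\ref{lem:mart}(b) and~\eqref{eq:transfer} give
\[
 \Pr\Bigl[\mathcal G,\ \sup_{t\le m^2}\Bigl|\int_0^tB^Y\Bigr|\ge\alpha hm\Bigr]
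 \le2\exp\Bigl\{\Bigl(C_2-\frac{\alpha^2}{C_5\omega^2}\Bigr)\frac{h^2}m\Bigr\}.
\]
We choose $\omega$ so that the right side is at most $2e^{-h^2/m}$. Then it is likely that $|\mathcal R_t|\le3\alpha hm$, and solving~\eqref{eq:ode} gives
\begin{equation}\label{eq:mode}
 |\Phi_t-e^{-D\lambda t}\Phi_0|\le6\alpha hm.
\end{equation}

\smallskip\noindent
\emph{Step 4: conclusion.}
Let $e_t(x)=\tilde\zeta_t(x)-hu(t/m^2,x/m)$, and work on the intersection of the likely events above. We have $\lambda m^2\to4\pi^2k^2$, and $u(t,\cdot)$ is a profile for every $t$. So by~\eqref{eq:initial}, \eqref{eq:mode} and Riemann sum approximation, for large $m$,
\[
 \Bigl|\frac1m\sum\nolimits_xe_t(x)e^{2\pi \mathrm ikx/m}\Bigr|\le C\alpha h\qquad(|k|\le k_0).
\]
Thus the convolution of $e_t$ with the Fej\'er kernel of order $k_0$ on $\Z_m$ is at most $Ck_0\alpha h$ in absolute value. This kernel is a probability distribution with second moment at most $Cm^2/k_0$. By~\eqref{eq:lip}, the convolution therefore differs from $e_t$ by at most $Ch(k_0^{-1/2}+\alpha)$. Since $|S|\le2\alpha h$, we obtain
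\[
 |\zeta_t(x)-hu(t/m^2,x/m)|\le Ch\,(k_0^{-1/2}+k_0\alpha)\qquad(x\in[0,m]).
\]
Taking $k_0$ large and then $\alpha$ small makes this at most $\eps h$.
\end{proof}

\section{The Single-Site Dynamics}\label{sec:single}

We now prove the following two theorems, for arbitrary admissible rates. Theorem~\ref{thm:main} is deduced from them at the end of the section.

\begin{theorem}\label{thm:cutoff}
Suppose that $0\le H'\le H\le n$ and $H/\sqrt n\to\infty$. Then for every $\eps\in(0,1)$,
\[
 \tmix(\eps)=(1+o(1))\,\frac{n^2}{\pi^2D}\log\frac H{\sqrt n}.
\]
\end{theorem}

\begin{theorem}\label{thm:gap}
There is a constant $C$ such that $\gap\ge1/(Cn^2)$ for all $n\ge C$ and every height set $\HH$, finite or infinite.
\end{theorem}

For $\HH=[0,n]$, the matching upper bound on the gap is proved in~\cite{MS}.

\subsection{Comparison with the ring}
Theorem~\ref{thm:ring} provides barriers for the pinned contour.

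\begin{lemma}\label{lem:barrier}
For every $\eps\in(0,1)$ there are $\delta\in(0,1)$ and $C_\eps$ with the following property. Let $u_0$ be a profile, $m\ge2N$, $\sqrt m\le h\le\delta m$ and $b\ge0$. In each case below, the conclusion holds for all $t\le m^2$ and $i\in[1,n]$ with probability at least $1-C_\eps(m/h^2)^4$.

\noindent(a) Suppose that $u(s,x)\ge0$ for $s\le1$ and $0\le x\le N/m$, and that $|\eta_0(i)|\le hu_0(i/m)+b$ for all $i\in[1,n]$. Then $|\eta_t(i)|\le hu(t/m^2,i/m)+b+\eps h$.

\noindent(b) Suppose that $u(s,0)=u(s,N/m)=0$ for $s\le1$, that $h\le H$, and that $\eta_0(i)\ge hu_0(i/m)-b$ for all $i\in[1,n]$. Then $\eta_t(i)\ge hu(t/m^2,i/m)-b-\eps h$.
\end{lemma}
\begin{proof}
Let $\zeta$ be given by Theorem~\ref{thm:ring} with $\eps/3$ in place of $\eps$, and let it share the clocks of $\eta$ at positions $1,\dots,n$. By decreasing $\delta$ we may assume $\eps h\ge3$. Put $b'=\lceil b+\eps h/3\rceil$, and work on the event of Theorem~\ref{thm:ring}.

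In case (a), the ring process $\zeta+b'$ lies between $hu+b$ and $hu+b+\eps h$. It starts above $\eta_0$ and stays non-negative on $[0,N]$. So it dominates the boundary values of $\eta$, and it never makes a downward move that would be suppressed for $\eta$ at the same height. By (M1) it stays above $\eta$. The lower bound on $\eta_t$ follows in the same way from the profile $-u_0$.

In case (b), the process $\zeta-b'$ lies between $hu-b-\eps h$ and $hu-b$. It starts below $\eta_0$, is non-positive at $0$ and $N$, and never exceeds $H$ on $[0,N]$. By (M1) it stays below $\eta$.
\end{proof}

From now on we write
\begin{equation}\label{eq:cos}
 r=e^{-4\pi^2D}<1,\qquad\varphi(x)=\cos2\pi\Bigl(x-\frac N{2m}\Bigr).
\end{equation}
If $u_0=\varphi$ then $u(t,\cdot)=r^t\varphi$. Also, $\varphi(x)\ge\cos(\pi N/m)$ for $0\le x\le N/m$.

\subsection{From arbitrary height to height $\sqrt n$}
Our first application gives exponential decay of the height, at a rate of the right order. Let
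\[
 V(y)=N(\cosh(y/N)-1),\qquad V(\eta)=V(|\eta|_\infty).
\]
Then $V(y)\ge y^2/(2N)$ for all $y$, and $V(y)\le y^2/N$ for $0\le y\le N$.

\begin{lemma}\label{lem:lyap}
Suppose that $H,H'\le n$, or that the rates are the averaging rates. Then for all $\eta_0$ and all $t\ge0$,
\[
 \E V(\eta_t)\le Ce^{-t/(CN^2)}V(\eta_0)+C.
\]
In particular, $\mu[V]\le C$ and $\mu[|\eta|_\infty^2]\le CN$.
\end{lemma}
\begin{proof}
Fix $\eps=(1-r)/2$ and the corresponding $\delta$ of Lemma~\ref{lem:barrier}. Let $m=KN$ and $T=m^2$, where the integer $K\ge2/\delta$ is so large that $\kappa:=\cos(\pi/K)\ge1/2$ and $\lambda:=(r+\eps)/\kappa<1$. Apply Lemma~\ref{lem:barrier}(a) with $u_0=\varphi$ and $h=y/\kappa$. It shows that if $|\eta_0|_\infty\le b+y$ with $b\ge0$ and $\sqrt m\le y\le N$, then
\begin{equation}\label{eq:step}
 |\eta_T|_\infty\le b+\lambda y\qquad\text{and}\qquad\sup_{t\le T}|\eta_t|_\infty\le b+4y,
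\end{equation}
except with probability $C(N/y^2)^4$.

To handle the exceptional event we need the crude bound
\begin{equation}\label{eq:crude}
 \E\cosh(2|\eta_t|_\infty/N)\le CN\cosh(2|\eta_0|_\infty/N)\qquad(t\le T).
\end{equation}
This is trivial if $H,H'\le n$. For the averaging rates, consider $G=\sum_i\cosh(2\eta(i)/N)$. By Lemma~\ref{lem:convex} with $Y\equiv0$, the bond clocks contribute non-positively to $LG$. The free clocks contribute at most $CG/N^2$, since any suppressed move would have increased $G$. So $LG\le CG/N^2$, which gives~\eqref{eq:crude}. Consequently $\E V(\eta_t)^2\le CN(N+V(\eta_0))^2$. By Cauchy--Schwarz, an event of probability $CN^{-4}$ contributes at most $CN^{-1/2}(1+V(\eta_0))$ to $\E V(\eta_t)$.

Let $y_0=|\eta_0|_\infty$. If $y_0\ge N$, use~\eqref{eq:step} with $y=N$ and $b=y_0-N$. Since $(\log V)'\ge1/N$, we get $V(\eta_T)\le e^{-(1-\lambda)}V(\eta_0)$ outside an event of probability $CN^{-4}$.

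If $y_0<N$, use~\eqref{eq:step} with $b=0$ and all $y$ between $y_1=\max\{y_0,\sqrt m\}$ and $N$. The event $|\eta_T|_\infty>\lambda N$ has probability at most $CN^{-4}$. Integrating the tail bound and using convexity of $V$,
\[
 \E V(\min\{|\eta_T|_\infty,\lambda N\})\le V(\lambda y_1)+C\int_{y_1}^N\frac yN\Bigl(\frac N{y^2}\Bigr)^4dy\le\lambda V(y_0)+C.
\]

In both cases, for large $n$, we have $\E V(\eta_T)\le\lambda'V(\eta_0)+C$ with a constant $\lambda'<1$. The same computations with the second bound in~\eqref{eq:step} give $\E V(\eta_t)\le CV(\eta_0)+C$ for $t\le T$. Iterating proves the first assertion, and letting $t\to\infty$ proves the second.
\end{proof}

\subsection{From height $\sqrt n$ to equilibrium}
For a positive probability density $f$ with respect to $\mu$, let $\Ent(f)=\mu[f\log f]$ and $\mathcal I(f)=\mathcal E(f,\log f)$. Let $\mathcal W(f)^2$ be the minimum of $\E\sum_i(X(i)-Y(i))^2$ over all couplings of $X\sim f\mu$ and $Y\sim\mu$.

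\begin{lemma}\label{lem:hwi}
For every finite height set, $\Ent(f)\le C\,\mathcal W(f)\sqrt{\mathcal I(f)}$.
\end{lemma}
\begin{proof}
Changing the admissible rates changes $\mathcal I(f)$ by at most a constant factor, so we may use the averaging rates. Write $c^\circ(x,x')\in[2q,2]$ for the rate of an allowed move $x\to x'$. Fix $s>0$. We construct a process $(X_t,Y_t)_{0\le t<s}$, started from an optimal coupling, with three kinds of transitions. Here $d=X-Y$.
\begin{enumerate}
\item Both contours obey the same free clocks and bond clocks.
\item $X$ makes each allowed move $X\to X'$ at the additional rate
\[
 e_1=c^\circ(X,X')\,(f(X')/f(X)-1)^+.
\]
At the same time $Y$ makes the same move (same position and direction), if that move is allowed for $Y$.
\item $Y(i)$ moves one step towards $X(i)$ at the additional rate $e_2=b_t|d(i)|$, where $b_t=2/(s-t)$.
\end{enumerate}
On its own, $X$ is a Markov chain with rates $c^\circ(x,x')\max\{1,f(x')/f(x)\}$. These are reversible for $f\mu$, so $X_t\sim f\mu$ for all $t$.

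Neither the free clocks nor the moves (2) increase any $|d(i)|$. By Lemma~\ref{lem:convex}, the bond clocks do not increase $\E\sum_id(i)^2$. The moves (3) give $d(i)^2$ the drift $-b_t|d(i)|(2|d(i)|-1)\le-b_td(i)^2$. Therefore
\begin{equation}\label{eq:contract}
 \E\sum\nolimits_id_t(i)^2\le(1-t/s)^2\,\mathcal W(f)^2.
\end{equation}
In particular, the density $g_t$ of $Y_t$ with respect to $\mu$ goes from $g_0=1$ to $f$ as $t\uparrow s$. It is positive for all $t<s$.

The contour $Y$ makes an allowed move $Y\to Y'$ at rate $c^\circ(Y,Y')+e$, where $e$ is the sum of the corresponding rates $e_1$ and $e_2$. Thus
\[
 \frac d{dt}\Ent(g_t)=\E\sum_{Y'}\bigl(c^\circ(Y_t,Y')+e\bigr)\log\frac{g_t(Y')}{g_t(Y_t)}.
\]
Let $\ell(x)=(1+x)\log(1+x)-x$. We apply the inequality $(1+x)\log z\le\ell(x)+z-1$ with $x=e/c^\circ$ and $z=g_t(Y')/g_t(Y_t)$. The terms $c^\circ\cdot(z-1)$ have total expectation $\mu[Lg_t]=0$. Since $\ell$ is convex and $\ell(x)\le x\log(1+x)$, we have
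\[
 c^\circ\,\ell(e/c^\circ)\le C\bigl(e_1\log(1+e_1)+e_2^2\bigr).
\]
When $e_1>0$ we have $\log(1+e_1)\le2\log(f(X')/f(X))$. As $X_t\sim f\mu$, the terms $e_1\log(1+e_1)$ therefore have total expectation at most $2\mathcal I(f)$. By~\eqref{eq:contract}, the terms $e_2^2$ have total expectation at most $4\mathcal W(f)^2/s^2$. Integrating over $t<s$ gives
\[
 \Ent(f)\le C\bigl(s\,\mathcal I(f)+\mathcal W(f)^2/s\bigr).
\]
Optimizing over $s$ completes the proof.
\end{proof}

The HWI inequality forces the entropy to decay like $1/t$, as it does for diffusions in a convex potential~\cite{OV}.

\begin{corollary}\label{cor:finish}
Under the hypothesis of Lemma~\ref{lem:lyap}, for all $\eta$ and all $t>0$,
\[
 \|\mu_t^\eta-\mu\|^2\le C\,(1+V(\eta))\,N^2/t.
\]
\end{corollary}
\begin{proof}
Let $f_t$ be the density of $\mu_t^\eta$. By Lemma~\ref{lem:lyap}, for all $t>0$,
\[
 \mathcal W(f_t)^2\le2n\bigl(\E|\eta_t|_\infty^2+\mu[|\cdot|_\infty^2]\bigr)\le A:=CN^2(1+V(\eta)).
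\]
Lemma~\ref{lem:hwi} now gives $\frac d{dt}\Ent(f_t)=-\mathcal I(f_t)\le-\Ent(f_t)^2/(CA)$. Hence $\Ent(f_t)\le CA/t$, and Pinsker's inequality finishes the proof.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}]
Put $t_*=\frac{N^2}{\pi^2D}\log(H/\sqrt N)$, so that $t_*/N^2\to\infty$. Fix $\gamma\in(0,1)$ and a large number $K$. In this proof $C$ may depend on $\gamma$ but not on $K$, and $O(\cdot)$ may depend on both.

\smallskip\noindent
\emph{Upper bound.}
Let $m=\lceil(2+\gamma)N\rceil$, $\kappa=\cos(\pi/(2+\gamma))>0$ and $r_1=r^{1-\gamma}$. Take $\delta$ from Lemma~\ref{lem:barrier} with $\eps=\kappa(r_1-r)$, and set $h_k=r_1^k\delta H$. Let $\mathcal A_k$ be the set of contours with $|\eta(i)|\le h_k\varphi(i/m)$ for all $i\in[1,n]$, where $\varphi$ is as in~\eqref{eq:cos}.

By Lemma~\ref{lem:lyap}, from any initial contour $\E|\eta_t|^2_\infty\le Ce^{-t/(CN^2)}H^2+CN$. Since $\varphi(i/m)\ge\kappa$, at time $KN^2$ the contour is in $\mathcal A_0$, except with probability $Ce^{-K/C}+o(1)$.

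If $h_k\ge\sqrt m$, then by Lemma~\ref{lem:barrier}(a) a contour in $\mathcal A_k$ is in $\mathcal A_{k+1}$ after time $m^2$, except with probability $C(m/h_k^2)^4$. Let $k_*$ be the first index with $h_{k_*}<K\sqrt m$. The failure probabilities for $k<k_*$ sum to at most $CK^{-8}$, and
\[
 k_*m^2=\frac{(2+\gamma)^2}{4(1-\gamma)}\,t_*+O(N^2).
\]
On $\mathcal A_{k_*}$ we have $V\le CK^2$. By Corollary~\ref{cor:finish}, a further time $K^4N^2$ then brings the variation distance below $C/K$.

Thus, uniformly in the initial contour, the distance at time $\frac{(2+\gamma)^2}{4(1-\gamma)}t_*+O(N^2)$ is at most $C/K+o(1)$. Taking $K$ large and then $\gamma$ small proves the upper bound.

\smallskip\noindent
\emph{Lower bound.}
Let $m=2N$, $r_2=r^{1+\gamma}$ and $s(x)=\sin2\pi x$. For $\alpha\in(0,1/2)$ consider the odd profile $u_0=\sgn(s)(|s|-\alpha)^+$. Then $u(t,0)=u(t,1/2)=0$ for all $t$. The sine coefficients of $s-u_0$ are at most $2\alpha$ in absolute value, and $|\sin2\pi kx|\le k\,s(x)$ for $0\le x\le1/2$. So if $\alpha$ is small enough,
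\[
 u(1,x)\ge\Bigl(r-2\alpha\sum_{k\ge1}k\,r^{k^2}\Bigr)s(x)\ge r_2\,s(x)\qquad(0\le x\le1/2).
\]
Take $\delta$ from Lemma~\ref{lem:barrier} with $\eps=\alpha r_2/2$, and set $h_k=r_2^k\delta H$. Let $\mathcal B_k$ be the set of contours with $\eta(i)\ge h_k(s(i/m)-\alpha)$ for all $i\in[1,n]$.

Start from the maximal contour, which lies in $\mathcal B_0$. By (M1), $\mu_t^{\eta_0}$ dominates $\mu$ at all times. So by Lemma~\ref{lem:lyap} we have $\eta_{km^2}\ge-\eps h_k$ everywhere, except with probability $CN/h_k^2$. If this holds and $\eta_{km^2}\in\mathcal B_k$, then $\eta_{km^2}(i)\ge h_ku_0(i/m)-\eps h_k$. Provided $h_k\ge\sqrt m$, Lemma~\ref{lem:barrier}(b) with $b=\eps h_k$ gives, except with probability $C(m/h_k^2)^4$,
\[
 \eta_{(k+1)m^2}(i)\ge r_2h_k\,s(i/m)-2\eps h_k=h_{k+1}(s(i/m)-\alpha).
\]
That is, $\eta_{(k+1)m^2}\in\mathcal B_{k+1}$.

Let $k_*$ be the last index with $h_{k_*}\ge K\sqrt m$, so that $k_*m^2=t_*/(1+\gamma)-O(N^2)$. At this time the contour is in $\mathcal B_{k_*}$ with probability at least $1-C/K^2$. On the other hand, $|\eta|_\infty\ge K\sqrt m/4$ on $\mathcal B_{k_*}$, so $\mu(\mathcal B_{k_*})\le C/K^2$ by Lemma~\ref{lem:lyap}. The variation distance is therefore at least $1-C/K^2$. Taking $K$ large and then $\gamma$ small proves the lower bound.
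\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By comparison of Dirichlet forms we may use the averaging rates. Suppose first that $\HH$ is finite. We use a weighted supremum norm, as in the proof of Harris' ergodic theorem in~\cite{HM}. Let $G=\sqrt{1+V}$. Let $f$ satisfy $Lf=-\gap\cdot f$ and $\mu[f]=0$, normalized so that $\max|f|/G=1$, and let $\eta$ attain this maximum. Then $e^{-t\,\gap}G(\eta)=|\mu_t^\eta[f]|$.

We bound the right side in two ways. By Lemma~\ref{lem:lyap},
\[
 |\mu_t^\eta[f]|\le\mu_t^\eta[G^2]^{1/2}\le\bigl(Ce^{-t/(CN^2)}G(\eta)^2+C\bigr)^{1/2}.
\]
By Cauchy--Schwarz, Lemma~\ref{lem:lyap} and Corollary~\ref{cor:finish},
\[
 |\mu_t^\eta[f]|\le\bigl(2\|\mu_t^\eta-\mu\|\,(\mu_t^\eta+\mu)[G^2]\bigr)^{1/2}\le CG(\eta)^{3/2}(N^2/t)^{1/4}.
\]
The first bound is at most $G(\eta)/2$ if $G(\eta)$ and $t/N^2$ both exceed a constant $C_6$. If $G(\eta)\le C_6$, the second bound is at most $G(\eta)/2$ once $t/N^2$ exceeds another constant. So $e^{-t\,\gap}\le1/2$ for $t=CN^2$, as required.

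If $\HH$ is infinite, apply the resulting Poincar\'e inequality to $\mu$ conditioned on $\{|\eta|_\infty\le k\}$, and let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to pass to discrete time; see~\cite{CSC} for general results of this type. Take $\HH=[0,n]$ and the Metropolis rates, and let $P=I+L/(4n)$. By Theorem~\ref{thm:cutoff}, the continuous-time chain has cutoff at $t_*=n^2\log n/(2\pi^2D_\beta)$. We must show that $P$ has cutoff at $4nt_*$. Fix $\gamma\in(0,1/2)$.

The kernel $e^{tL}$ is $P$ raised to a Poisson power of mean $4nt$. For $t=(1-\gamma)t_*$, this power exceeds $(1-2\gamma)4nt_*$ with probability $1-o(1)$. Since the distance to $\mu$ is non-increasing, the worst-case distance of $P$ after $\lfloor(1-2\gamma)4nt_*\rfloor$ steps is $1-o(1)$.

For the upper bound, note that $P=(I+\tilde P)/2$ with $\tilde P$ stochastic. If $A,A'$ are independent Poisson variables of mean $k/2$, then
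\[
 \binom kj2^{-k}=\frac{\Pr[A=j]\Pr[A'=k-j]}{\Pr[A+A'=k]}\le C\Pr[A=j].
\]
So $P^k\le Ce^{kL/(4n)}$ entrywise. Take $k=\lceil(1+\gamma)4nt_*\rceil$. Then, uniformly in $\eta$, the law $P^k(\eta,\cdot)$ is the sum of a measure $f\mu$ with $0\le f\le C$ and a measure of mass $o(1)$. The eigenvalues of $P$ are non-negative. After $j=\lceil\gamma nt_*\rceil$ further steps, the distance to $\mu$ is therefore at most $C(1-\gap/(4n))^j+o(1)$. This is $o(1)$ by Theorem~\ref{thm:gap}. As $\gamma$ is arbitrary, the asymptotics follow. The bounds~\eqref{eq:Dbounds} are proved in Appendix~\ref{app:D}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:decomp}}\label{app:decomp}

We work in $L^2(\nu)$ on $\Z^\Z$, with the equivalent inner product $\langle u,u'\rangle=\nu[c_0uu']$. The maps $T_j^{\pm1}$ commute and have bounded local Radon--Nikodym derivatives. So the operators $\nabla_j$ and their $\nu$-adjoints $\nabla_j^*$ are uniformly bounded, and they map bounded local functions to bounded local functions. Let
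\[
 \mathcal X=\{\overline{\nabla F}:F\text{ bounded and local}\},\qquad
 \mathcal Y=\{\bar v:v\text{ a local field with }B^v=0\},
\]
and let $\mathcal K=(\mathcal X+\mathcal Y)^\perp$. We must show that $D>0$ and that $1-D\theta/c_0$ is orthogonal to $\mathcal K$.

\subsection*{Reduction to a sign property}
For any local field $v$,
\begin{equation}\label{eq:pair}
 \langle u,\bar v\rangle=\sum\nolimits_j\nu[c_jv_j\,\tau_ju].
\end{equation}
By~\eqref{eq:parts}, this vanishes if $B^v=0$ and there is a local $g$ of polynomial growth with $\tau_ju=\nabla_jg$ whenever $v_j\ne0$. For $u=\overline{\nabla F}$ we can take $g=\sum_{|x|\le k}\tau_xF$ with $k$ large. For $u=1$ we can take $g=-\sum_{|i|\le k}i\,\xi(i)$. So $\mathcal X$ and $1$ are orthogonal to $\mathcal Y$.

Next, by~\eqref{eq:theta}, for large $k$,
\begin{equation}\label{eq:telescope}
 \langle\theta/c_0,\overline{\nabla F}\rangle=\sum_{|x|\le k}\nu[(\xi(-x)-\xi(1-x))F]=\nu[(\xi(-k)-\xi(k+1))F]=0.
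\end{equation}
Taking $g=\xi(0)$ in~\eqref{eq:theta} gives $\langle\theta/c_0,1\rangle=\chi$.

Let $\psi$ be the orthogonal projection of $1$ onto $\mathcal X^\perp$. These facts and~\eqref{eq:D} show that
\[
 \psi\in\mathcal K,\qquad\langle\psi,1\rangle=\langle\psi,\psi\rangle=\chi D,\qquad\langle\psi,\theta/c_0\rangle=\chi.
\]
Hence $\psi\ne0$, $D>0$, and $1-D\theta/c_0$ is orthogonal to $\psi$. It now suffices to prove that $\dim\mathcal K\le1$. This follows from the next statement, which shows that the only element of $\mathcal K$ with mean zero is $0$.

\begin{lemma}\label{lem:PF}
If $u\in\mathcal K$, then either $u>0$ a.s.\ or $u\le0$ a.s.
\end{lemma}

\subsection*{A quadratic form}
For $i\ne j$, define
\begin{gather*}
 A_1=c_ic_j,\qquad A_3=c_i\,(c_j\circ T_i),\qquad A_4=c_j\,(c_i\circ T_j),\\
 A_2=A_3\,\frac{c_i^-\circ T_iT_j}{c_i^-\circ T_i}=A_4\,\frac{c_j^-\circ T_iT_j}{c_j^-\circ T_j},
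\end{gather*}
where the last equality follows from detailed balance. By admissibility, applying $T_j$ can only increase $c_i^+$ and decrease $c_i^-$, and likewise with $i$ and $j$ exchanged. Therefore
\begin{equation}\label{eq:weights}
 \gamma_{ij}:=\max\{A_1,A_2\}\le\min\{A_3,A_4\}.
\end{equation}
If $i$ and $j$ are not adjacent, then all four functions equal $c_ic_j$.

For a bounded local $u$, consider the field $U_j=\tau_ju$ on a ring of large length $m$, and put
\begin{equation}\label{eq:Qdef}
 Q(u,u)=\frac1m\Bigl\{\nu[(B^U)^2]+\sum_{\{i,j\}:\,i\ne j}\nu\bigl[\gamma_{ij}(\nabla_jU_i-\nabla_iU_j)^2\bigr]\Bigr\}\ge0.
\end{equation}
We expand this expression. Write $B^U=\sum_jb_j$, where $b_j=c_j^+U_j-c_j^-\,U_j\circ T_j^{-1}$. For a pair $i\ne j$, let $\hat U_i=U_i\circ T_j$ and $\hat U_j=U_j\circ T_i$. Changing variables by detailed balance gives
\[
 \nu[b_ib_j]=\nu[A_1U_iU_j+A_2\hat U_i\hat U_j-A_3U_i\hat U_j-A_4\hat U_iU_j].
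\]
So, with $\gamma=\gamma_{ij}$, the total contribution of the pair $\{i,j\}$ to the braces in~\eqref{eq:Qdef} is
\begin{multline*}
 \nu\bigl[\gamma(\nabla_jU_i)^2+\gamma(\nabla_iU_j)^2\bigr]\\
 -2\nu\bigl[(\gamma-A_1)U_iU_j+(\gamma-A_2)\hat U_i\hat U_j+(A_3-\gamma)U_i\hat U_j+(A_4-\gamma)\hat U_iU_j\bigr].
\end{multline*}
By~\eqref{eq:weights}, the four coefficients in the second line are non-negative, and they vanish unless $i,j$ are adjacent. For the diagonal terms, the same change of variables gives
\[
 \nu[b_0^2]=\nu[\gamma_{00}(\nabla_0u)^2]+\nu[\Lambda u^2],\qquad\gamma_{00}:=c_0\,(c_0\circ T_0),
\]
with $\Lambda$ a bounded function. Summing and polarizing, we find that $Q$ does not depend on the large integer $m$, and that
\begin{equation}\label{eq:Q}
 Q(u,f)=\sum_{j\in\Z}\nu[\gamma_{0j}\nabla_ju\,\nabla_jf]+\nu[\Lambda uf]-\nu[u\,Kf].
\end{equation}
Here $K$ is a bounded symmetric operator on $L^2(\nu)$ that preserves non-negativity. The weight $\gamma_{0j}$ depends only on $\xi(0),\xi(1),\xi(j),\xi(j+1)$, and is bounded above and below by positive constants.

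Formula~\eqref{eq:Q} defines $Q(u,f)$ for all $u\in L^2$ and all local $f\in L^2$, since the sum is then finite. By approximation, $Q$ is positive semidefinite on local functions in $L^2$. We claim that
\begin{equation}\label{eq:weak}
 Q(u,f)=0\qquad\text{for all }u\in\mathcal K\text{ and all local }f\in L^2.
\end{equation}
It is enough to consider bounded $f$. For bounded local $u$, polarizing~\eqref{eq:Qdef} and using translation invariance, \eqref{eq:parts} and~\eqref{eq:pair}, we get
\[
 Q(u,f)=-\langle u,\overline{\nabla F}\rangle+\sum_{j\ne0}\nu\bigl[G_j(\nabla_ju-\nabla_0\tau_ju)\bigr],
\]
where $F=c_0^+f-c_0^-\,f\circ T_0^{-1}$ and $G_j=\frac12\gamma_{0j}(\nabla_jf-\nabla_0\tau_jf)$. Only finitely many $G_j$ are nonzero. The $j$th term of the sum equals $\langle u,\bar v\rangle$ for the local field whose two components are
\[
 v_0=\nabla_j^*G_j/c_0,\qquad v_j=-\nabla_0^*G_j/c_j.
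\]
Since $\nabla_0\nabla_j=\nabla_j\nabla_0$, \eqref{eq:parts} shows that $B^v=0$. Thus $Q(\cdot,f)$ is the inner product with an element of $\mathcal X+\mathcal Y$, on bounded local functions and so by continuity on all of $L^2$. This proves~\eqref{eq:weak}.

\begin{proof}[Proof of Lemma~\ref{lem:PF}]
Let $u_k$ be the conditional expectation of $u$ given $\xi(-k),\dots,\xi(k)$, so that $u_k\to u$ in $L^2$. By~\eqref{eq:weak}, $Q(u_k,u_k)=Q(u_k-u,u_k)$. In~\eqref{eq:Q}, the $j$th term of this quantity is
\[
 \nu[(u_k-u)\,\nabla_j^*(\gamma_{0j}\nabla_ju_k)].
\]
It vanishes for $-k\le j<k$, because the second factor then depends only on $\xi(-k),\dots,\xi(k)$. It also vanishes for $j>k$ and for $j<-k-1$, because then $\nabla_ju_k=0$. Only two values of $j$ remain, along with the terms involving $\Lambda$ and $K$. Hence
\[
 Q(u_k,u_k)\le C\|u_k-u\|_2\|u\|_2\longrightarrow0.
\]

Let $f_k=u_k^+$. By~\eqref{eq:Q} we have $Q(u_k^+,u_k^-)\le0$, so $Q(f_k,f_k)\le Q(u_k,u_k)\to0$. Fix $\delta>0$ and let $g_k=(1-f_k/\delta)^+$. Since $\Lambda$ and $K$ are bounded, $\sum_j\nu[\gamma_{0j}(\nabla_jf_k)^2]$ is bounded in $k$. Since $|\nabla_jg_k|\le|\nabla_jf_k|/\delta$, so is $Q(g_k,g_k)$. By Cauchy--Schwarz, $Q(f_k,g_k)\to0$.

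On the other hand, $\nabla_jf_k\,\nabla_jg_k\le0$ for every $j$, and also $0\le f_kg_k\le\delta$ and $\nu[f_kKg_k]\ge0$. So for each fixed $j$, \eqref{eq:Q} gives
\[
 \nu\bigl[\gamma_{0j}|\nabla_jf_k|\,|\nabla_jg_k|\bigr]\le\delta\|\Lambda\|_\infty-Q(f_k,g_k).
\]
Letting $k\to\infty$ and then $\delta\to0$, we obtain
\[
 \nu\bigl[|\nabla_ju^+|\,|\nabla_j\mathbf 1_{\{u\le0\}}|\bigr]=0.
\]
Wherever the second factor is nonzero, so is the first. Hence the event $\{u\le0\}$ is invariant, up to null sets, under every $T_j$ and all its powers. The exchange of $\xi(j)$ and $\xi(j+1)$ is the map $\xi\mapsto T_j^{\,\xi(j+1)-\xi(j)}\xi$, so the event is invariant under finite permutations. By the Hewitt--Savage zero--one law, it has probability $0$ or $1$.
\end{proof}

\section{Equilibrium bounds}\label{app:eq}

\begin{proof}[Proof of Lemma~\ref{lem:eq}]
(a) Let $w(x)=\sum_{i=1}^x(\xi(i)-\varrho(a))$, and let $2^k$ be the least power of two exceeding $m$. For a dyadic subinterval $I$ of $[0,2^k-1]$ of length $\ell\ge2$, with left and right halves $I^-$ and $I^+$, put
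\[
 Z_I=\frac1\ell\Bigl(\sum_{x\in I^+}w(x)-\sum_{x\in I^-}w(x)\Bigr).
\]
This is a linear combination of at most $\ell$ independent centered variables with bounded coefficients. So $\nu_a[Z_I^6]\le C\ell^3$ and $\nu_a[Z_I^8]\le C\ell^4$. Moreover $|\nabla_jZ_I|\le2/\ell$, and $\nabla_jZ_I\ne0$ for at most $\ell$ values of $j$. Lemma~\ref{lem:mart}(c) with $g=Z_I^4$ gives
\[
 \E\sup_{t\le m^2}Z_I(\xi_t)^8\le C(\ell^4+m^2\cdot\ell\cdot\ell^{-2}\cdot\ell^3)\le Cm^2\ell^2.
\]
There are at most $2m/\ell$ dyadic intervals of length $\ell$. Hence $R_\ell=\max_{|I|=\ell}\sup_t|Z_I(\xi_t)|$ has $L^8$ norm at most $Cm^{3/8}\ell^{1/8}$.

The averages of $w$ over $I^\pm$ differ from its average over $I$ by $\pm Z_I$. So $w(x)$ differs from the average over $[0,2^k-1]$ by at most $\sum_{I\ni x}|Z_I|$. By periodicity it follows that $R\le C\sum_\ell R_\ell$. Summing over dyadic $\ell\le2m$ gives $\|R\|_8\le C\sqrt m$.

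(b) The variables $\tau_jW$ have finite range of dependence and uniformly bounded moments of all orders. By a fourteenth moment bound, the set $\mathcal A$ on which their average deviates by more than $\omega$ has $\nu_a(\mathcal A)=O(m^{-7})$. By reversibility, the expected number of jumps into $\mathcal A$ up to time $m^2$ is at most $2\cmax m^3\nu_a(\mathcal A)$.
\end{proof}

\section{Bounds on the diffusion coefficient}\label{app:D}

Write $c_0^{\circ,\pm}$ for the averaging rates at position $0$, and $c_0^\circ=c_0^{\circ,+}$. They satisfy the gradient condition
\[
 c_0^{\circ,+}-c_0^{\circ,-}=(1-q)(\sgn\xi(1)-\sgn\xi(0)).
\]
By detailed balance, $\nu[c_0^\circ\nabla_0g]=-\nu[g\,(c_0^{\circ,+}-c_0^{\circ,-})]$. Telescoping as in~\eqref{eq:telescope} then gives $\nu[c_0^\circ\,\overline{\nabla F}]=0$. So $\nu[c_0^\circ(1+\overline{\nabla F})]=\nu[c_0^\circ]$ for every $F$. Using Cauchy--Schwarz for the lower bound and $F=0$ for the upper bound, any admissible rates satisfy
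\[
 \frac{\nu[c_0^\circ]^2}{\nu[(c_0^\circ)^2/c_0]}\le\chi D\le\nu[c_0].
\]
Under $\nu$, the number of higher neighbors is binomial with parameters $2$ and $p/(1+p)$. Hence $\nu[c_0^\circ]=2p$. For the averaging rates the two bounds coincide, and $D=(1-p)^2$. For the heat-bath rates this gives $D=(1-p)^2/(2+2q)=\frac12(1-1/\cosh\beta)$.

For the Metropolis rates,
\[
 \nu[c_0]=\frac{2p}{1+p},\qquad\nu[(c_0^\circ)^2/c_0]=\frac{2p\,(4p+(1+p^2)^2)}{(1+p)^2}.
\]
The upper bound reads $D_\beta\le(1-p)^2/(1+p)$. The ratio of the lower bound to the upper bound is $(1+p)^3/(4p+(1+p^2)^2)$. This is at least $9/10$, because for $0<p<1$,
\[
 10(1+p)^3-9\bigl(4p+(1+p^2)^2\bigr)=(1-3p)^2+3p^2+p^3(10-9p)>0.
\]
This proves~\eqref{eq:Dbounds}.

\end{document}
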